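\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}\def\T{{\mathbb T}}
\def\E{{\mathbb E}}\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cE{{\mathcal E}}\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}\def\cV{{\mathcal V}}
\def\bp{{\mathbf p}}\def\bq{{\mathbf q}}\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\title{Mixing of the Pascal adic transformation for every Bernoulli measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Pascal adic transformation sends a dyadic integer to the next one with the same sum of binary digits. Its non-atomic ergodic measures are the Bernoulli measures $\mu_p$, $0<p<1$. We prove that it is mixing for every one of them, with no arithmetic condition on $p$. Its partial rigidity rate is therefore zero, in contrast with the systems given by the sum of digits modulo $M$. The proof combines a rigidity theorem for multiples of binomial coefficients modulo one with an averaging argument over Rokhlin towers of comparable height.
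\end{abstract}

\maketitle

\section{Introduction}

An invertible measure preserving system $(X,\mu,T)$ is \emph{mixing} when $\mu(A\cap T^{-t}B)\to\mu(A)\mu(B)$ for all measurable $A,B$. For systems built from Rokhlin towers by an explicit rule, the usual obstruction is \emph{partial rigidity}: there are $\delta>0$ and $t_j\to\infty$ with $\liminf\mu(A\cap T^{-t_j}A)\geq\delta\mu(A)$ for every $A$. This is why substitutions, interval exchanges and systems of exact finite rank do not mix \cite{Dan,DK,Kat}. The best $\delta$, called the partial rigidity rate, was studied by Donoso, Maass and Radi\'c \cite{DMR}. Radi\'c \cite{Rad} then computed it for the subshift generated by a strongly $q$-additive function modulo $M$. For the binary sum of digits $s_2$, the rate is the supremum over $t\geq1$ of the density of
\[
\{n\in\N\colon s_2(n+t)=s_2(n) \pmod M\}.
\]
Taking $t=1$ shows that it is at least $1/4$ for every $M$.

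In this paper the congruence is replaced by an equality. Identify $X=\{0,1\}^\N$ with the dyadic integers. For $x\notin\Z$, the points $x$ and $x+t$ differ in finitely many digits, so $s_2(x+t)-s_2(x)$ makes sense. The \emph{Pascal adic transformation} is $Tx=x+t$, where $t\geq1$ is the least integer for which this difference is zero. In digits,
\[
T(0^i1^j\,10\,x')=1^j0^i\,01\,x'.
\]
It appears in the work of Hajian, Ito and Kakutani \cite{HIK} and is Vershik's basic example of an adic transformation. Its non-atomic ergodic measures are the product measures $\mu_p$, $0<p<1$, under which each digit is $1$ with probability $p$ (see \cite{MP}). Our main result is the following.

\begin{theorem}\label{thm main}
For every $p\in(0,1)$, the system $(X,\mu_p,T)$ is mixing.
\end{theorem}

These systems are totally ergodic \cite{MP,PS} and loosely Bernoulli \cite{JR}, and they have a topologically weakly mixing model of cubic complexity \cite{MP}. Vershik conjectured in the 1980s that $T$ is weakly mixing. He described a plan of proof in \cite{V1} and explained in \cite{V2} that the conjecture was still open. The mixing question is also raised in \cite{JRV}. We need weak mixing as one step and know of no published proof, so we include one.

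The difficulty in treating every $p$ is the following. When $p\neq1/2$, each tower is cut in proportions close to $p$ and $1-p$, so the towers do not resemble those of an odometer. Fourier analysis then leads to the fractional parts of $\xi p^{-i}(1-p)^{-j}$. Already for $p=1/3$ these include $\xi(3/2)^j$, about which very little is known. We avoid them by using that the true proportion after $n$ steps is random, with fluctuations of size $n^{-1/2}$.

Before stating the arithmetic input, we fix some notation. A \emph{vertex} is a pair $v=(k,m)\in\N^2$. It has \emph{level} $|v|=k+m$, \emph{slope} $k/|v|$ and \emph{height} $h(v)=\binom{k+m}{k}$. Vertices are ordered coordinatewise, and $\nabla(v,s)=\{w\in\N^2\colon w\leq v,\ |w|\geq|v|-s\}$. We write $\|\cdot\|$ for the distance to $\Z$.

\begin{theorem}\label{thm rigid}
Let $v=(k,m)$ have sufficiently large level $n$. Let $r=\lceil2\log n\rceil$, $(\log n)^3\leq s\leq\min(k,m)$, $\eta\leq1/10$ and $\alpha\in\R$. If $\|\alpha h\|\leq\eta$ on $\nabla(v,s)$, then there is $\rho\in\R$ such that
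\[
\rho h\in\Z\quad\text{and}\quad|\alpha-\rho|\,h\leq\eta\qquad\text{on }\nabla(v-(r,r),\,s-3r-1).
\]
\end{theorem}

Earlier results on the sequences $\alpha\binom nk$ are due to Adams and Petersen \cite{AP}.

The proof of Theorem \ref{thm main} has three parts. First, Theorem \ref{thm rigid} implies that frequencies which resonate with the heights for $n^\theta$ consecutive levels carry little spectral mass. Second, a version of the Erd\H{o}s--Kahane argument \cite{Erd,Kah} extends this to every set of frequencies that is thin over a range of scales of ratio slightly less than $n^{1/2}$. Third, averaging over the towers of height about $t$ shows that the correlation at time $t$ comes from such a thin set. The use of the Erd\H{o}s--Kahane argument for spectral measures goes back to Bufetov and Solomyak \cite{BS}. The idea of obtaining mixing from slowly varying return times is familiar from staircase transformations \cite{Ada}. We do not obtain a rate of mixing, and we do not treat other $q$-additive functions.

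\textbf{Organization of the paper:} Section \ref{sec prelim} describes the towers and the analytic tools. Theorem \ref{thm rigid} is proved in Section \ref{sec binomial}. The three parts above occupy Sections \ref{sec resonant}, \ref{sec thin} and \ref{sec proof}. The appendix proves a classical criterion for eigenvalues.

\section{Preliminaries}\label{sec prelim}

Fix $p$ and write $\mu=\mu_p$, $\bp=(p,1-p)$ and $H=-p\log p-(1-p)\log(1-p)$. Let $\T=\R/\Z$ and $e(\alpha)=\exp(2\pi i\alpha)$. Fix a function $f$ of finitely many digits with $|f|\leq1$ and $\int f\,d\mu=0$. Implied constants may depend on $p$ and on parameters that have been fixed, and $n$ is always large.

A point $x$ defines a path $(v_l)_{l\in\N}$, where $v_l$ counts the ones and the zeros in $x_0\cdots x_{l-1}$. Under $\mu$ this is a random walk with drift $\bp$. We also use the fixed path $\gamma_l=(\lfloor pl\rfloor,l-\lfloor pl\rfloor)$. At high levels and slopes close to $p$, one step multiplies $h$ by a factor in $[1+1/C_0,C_0]$, where $C_0=2/\min(p,1-p)$.

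The $h(v)$ words that lead to $v$, ordered as integers, form the \emph{tower} $v$. The rank of $x_0\cdots x_{l-1}$ in its tower is
\[
\rk_l(x)=\sum_{i<l}x_i\,h(v_{i+1}-(0,1)),
\]
where $h=0$ outside $\N^2$. Unless this rank is maximal, $T$ increases it by one and leaves the later digits unchanged. Replacing $x_lx_{l+1}=10$ by $01$ increases $\rk_{l+2}$ by $h(v_l)$.

Let $\PP_v$ be $\mu$ conditioned on visiting $v$. It is uniform on the words that lead to $v$. A vertex $v$ of level $n$ is \emph{balanced} if its slope is within $n^{-1/3}$ of $p$. For such $v$, and a word $y$ with $i$ ones and $j$ zeros where $i+j\leq n^{1/10}$,
\begin{equation}\label{eq compare}
\PP_v(x_{n-i-j}\cdots x_{n-1}=y)=\frac{h(v-(i,j))}{h(v)}=(1+o(1))\,p^i(1-p)^j .
\end{equation}
For a fixed $K\geq1$ let $\cC_n$ be the set of vertices within distance $K\sqrt n$ of $n\bp$. All statements about $\cC_n$ hold for every $K$.

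For a function $g$ of the first $|v|$ digits, put $\hat g_v(\alpha)=\E_v[g\,e(\alpha\rk_{|v|})]$. The spectral measure of the tower $v$ is
\[
d\sigma_v=h(v)|\hat f_v(\alpha)|^2\,d\alpha ,
\]
and its mass is at most $1$. For $u\leq v$, let $\varphi_{u,v}(\alpha)$ be the mean of $e(\alpha(\rk_{|v|}-\rk_{|u|}))$ over the paths from $u$ to $v$. For large levels $l_0<\dots<l_j=|v|$, the Markov property gives
\begin{equation}\label{eq product}
\hat f_v(\alpha)=\E_v\Big[\hat f_{v_{l_0}}(\alpha)\prod_{i=1}^j\varphi_{v_{l_{i-1}},v_{l_i}}(\alpha)\Big].
\end{equation}

We use four classical estimates. By the large sieve \cite{Mon}, if $E\subset\T$ has at most $M$ points in each arc of length $1/h(v)$, then
\begin{equation}\label{eq sieve}
\sum_{\alpha\in E}|\hat g_v(\alpha)|^2\ll M\,\E_v|g|^2 .
\end{equation}
If $\pi_1,\dots,\pi_M$ are $\delta$-separated real numbers and $I$ is an interval, then \cite{MV}
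\begin{equation}\label{eq mean}
\int_I\Big|\sum_je(\xi\pi_j)\Big|^2d\xi\ll M(|I|+1/\delta).
\end{equation}
Gallagher's lemma \cite[Lemma 1]{Gal} states that
\begin{equation}\label{eq gallagher}
\int_{-r}^r\Big|\sum_jc_je(j\beta)\Big|^2d\beta\ll r^2\int_\R\Big|\sum_{y<j\leq y+1/(2r)}c_j\Big|^2dy .
\end{equation}
Finally, Weyl's estimate \cite[Proposition 4.3]{GT} gives for each $D$ a constant $C_D$ with the following property. If $|\frac1J\sum_{j<J}e(\sum_{r\leq D}a_rj^r)|\geq\delta$ and $0<\delta<1/2$, then some integer $1\leq b\leq\delta^{-C_D}$ satisfies $\|ba_r\|\leq\delta^{-C_D}J^{-r}$ for $1\leq r\leq D$.

\begin{lemma}\label{lem sieve}
In \eqref{eq product}, let $\Pi(\alpha)$ be the squared modulus of the product, and let $\cG$ be an event determined by $v_{l_0},\dots,v_{l_j}$. Suppose that $E$ has at most $M'$ points in each arc of length $1/h(v)$ and, on $\cG$, at most $M$ points in each arc of length $1/h(v_{l_0})$. Then
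\[
\sum_{\alpha\in E}|\hat f_v(\alpha)|^2\ll M'\,\PP_v(\cG^c)+M\max_{\alpha\in E}\E_v[1_\cG\Pi(\alpha)].
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq sieve} to $f1_{\cG^c}$. By Cauchy--Schwarz, the transform of $f1_\cG$ has squared modulus at most $\E_v[1_\cG\Pi]\,\E_v[1_\cG|\hat f_{v_{l_0}}|^2]$. Sum over $E$ and apply \eqref{eq sieve} at $v_{l_0}$.
\end{proof}

\begin{lemma}\label{lem visit}
Suppose that the walk started at a vertex $u$ of level $l$ visits, with probability at least $c$, a vertex of level at most $l'-2$ where $\|\alpha h\|>\eta$. Then
\[
\E\big[|\varphi_{u,v_{l'}}(\alpha)|^2\mid v_l=u\big]\leq1-c\,p(1-p)\eta^2 .
\]
\end{lemma}

\begin{proof}
For one of the two parities, such a visit occurs at a level of that parity with probability at least $c/2$. By Jensen's inequality, the left side is at most the mean of $\prod_i|\varphi_{v_i,v_{i+2}}(\alpha)|^2$, taken over $i\in[l,l'-2]$ of that parity. At the first such visit, the next two digits differ with probability $2p(1-p)$. The corresponding factor is then $\cos^2(\pi\alpha h(v_i))\leq1-\eta^2$.
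\end{proof}

\section{Multiples of binomial coefficients}\label{sec binomial}

\begin{lemma}\label{lem edge}
Let $\rho\in\R$.
\begin{enumerate}
\item If $\rho h\in\Z$ on $\nabla((k,m),s)$, then $\rho h(k+1,m')\bmod1$ takes a single value $\vartheta$ for the $m'\in\N$ with $m-s-1\leq m'\leq m$. Moreover $(k+1)\vartheta=0$ in $\T$.
\item If $\rho h\in\Z$ along a path of $s$ steps ending at $v$, then $\rho h\in\Z$ on $\nabla(v,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $h(k+1,m')-h(k+1,m'-1)=h(k,m')$ and $(k+1)h(k+1,m)=(k+m+1)h(k,m)$. Part (2) follows by induction from (1) and its mirror image.
\end{proof}

Let $a$ be a variable and $b=1-a$. For $w=(k,m)$ put $G_w=a^{-k-1}b^{-m-1}$, and let $\Res$ denote the residue at $a=0$. Then $\Res G_w=h(w)$, and Pascal's rule is the identity $a+b=1$. Derivatives have residue zero, and
\begin{equation}\label{eq derivative}
G_w'=-(k+1)G_{w+(1,0)}+(m+1)G_{w+(0,1)} .
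\end{equation}

\begin{lemma}\label{lem gcd}
Let $v=(k,m)$ have large level $n$ and slope in $[p/2,(1+p)/2]$, and let $1\leq s\leq n^{1/10}$. If $\rho\neq0$ and $\rho h\in\Z$ on $\nabla(v,s)$, then $|\rho|h(v)\geq n^{(s-1)/6}$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem there are integers $1\leq q\leq n^{1/4}$ and $q'$ with $|qk-q'n|\leq n^{3/4}$. Necessarily $0<q'<q$. Put $R_j=\Res(G_v(qa-q')^j)$, so that $\rho R_j\in\Z$ for $j\leq s$. The derivative of $G_v\,ab\,(qa-q')^j$ has residue zero, which gives
\[
(n-j)R_{j+1}+\big(q'n-qk+j(q-2q')\big)R_j+jq'(q-q')R_{j-1}=0 .
\]
Hence $|R_{j+1}|\leq4n^{-1/4}|R_j|+2n^{-2/5}|R_{j-1}|$, the last term being absent for $j=0$. By induction, $|R_j|\leq n^{-j/6}h(v)$. If $R_{s-1}=R_s=0$, the recurrence would give $R_0=0$, which is false. So $|\rho R_j|\geq1$ for $j=s-1$ or $j=s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rigid}]
The span of the $G_w$ with $w\in\nabla(v,s)$ is $G_v\R[a]_{\leq s}$, and those of lowest level form a basis. The representatives of $\alpha h(w)\bmod1$ in $[-\eta,\eta]$ satisfy Pascal's rule, because $3\eta<1$. They are therefore the values $\Lambda(G_w)$ of a linear functional $\Lambda$ on this span. On integer combinations of the $G_w$ we have $\Lambda\equiv\alpha\Res\pmod1$.

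Put $J(G)=\Lambda(G')$. For $w\in\nabla(v-(1,1),s-2)$, the number $J(G_w)$ is an integer, and $|J(G_w)|\leq n$ by \eqref{eq derivative}. We show that $J$ vanishes on a slightly smaller triangle.

\underline{Step 1: $J$ is supported at the primitive sixth roots of unity.} Let $\Phi=1-ab=a^2+ab+b^2$ and $Q=ab\Phi$. The roots of $\Phi$ are $\omega=e(1/6)$ and $\bar\omega=1-\omega$. Cauchy's identity
\begin{equation}\label{eq cauchy}
5Q=1-a^5-b^5
\end{equation}
shows that the integer $J(G_wQ^r)$ has modulus at most $(3/5)^rn<1$ for $w\in\nabla(v-(1,1),s-2-5r)$.

Put $v'=v-(r+1,r+1)$ and $s'=s-3r-2$. Then $J$ kills the multiples of $\Phi^r$ in $G_{v'}\R[a]_{\leq s'}$. On that space it therefore has the form
\[
J(G)=\re\sum_{j<r}c_j\,G^{(j)}(\omega)/j!,\qquad c_j\in\mathbb C .
\]
From now on, let this formula define $J$ on $\Z[a^{\pm1},b^{\pm1}]$. Since $a$ and $b$ are units in $\Z[a]/(\Phi^r)$, every element of that ring is congruent modulo $\Phi^r$ to an element of $G_{v'}\Z[a]_{<2r}$. So $J$ is still integer valued.

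\underline{Step 2: $c_0=0$.} Fix $\iota\in\{0,1\}$. Let $P_1$ be the Taylor polynomial of degree $r-1$ at $\omega$ of $\omega^\iota G_{v'}^{-1}(a-\bar\omega)^{-r}$. Let $P_2$ be the sum of $(a-\bar\omega)^rP_1$ and its conjugate. Then $P_2$ is real, has degree less than $2r$, and has coefficients of size at most $n^{O(r)}$. Also $G_{v'}P_2$ agrees with the constant $\omega^\iota$ to order $r$ at $\omega$. Hence
\[
|\re(\omega^\iota c_0)|=|J(G_{v'}P_2)|\leq n^{O(r)} .
\]

The polynomial $P(i)=\re\sum_{j<r}c_j\binom ij\omega^{\iota-j}$ equals the integer $J(a^i)$ when $i\equiv\iota\pmod6$. So $6^rr!P$ has integer coefficients. Let $q$ be a prime with $r<q\leq s'/12$, and choose $i\equiv\iota\pmod6$ divisible by $q$.

We have $a^6\equiv b^6\equiv1$ modulo $\Phi$, so $a^{6q}\equiv b^{6q}\equiv1$ modulo $(q,\Phi^r)$. Thus $a^i$ is congruent modulo $(q,\Phi^r)$ to some $G_w$, with $w\in\nabla(v',s')$, whose two exponents are divisible by $q$. By \eqref{eq derivative}, $G_w'/q$ is an integer combination with residue zero. So $q$ divides $J(G_w)$, and hence also $P(i)$.

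It follows that every such $q$ divides the integer $6^rr!P(0)=6^rr!\re(\omega^\iota c_0)$. This integer has modulus at most $\exp(O(\log^2n))$. By Chebyshev's bound, the product of these primes exceeds $e^{cs}$ for some $c>0$. So the integer is zero for both values of $\iota$, and $c_0=0$.

\underline{Step 3: $J=0$.} Put $\Lambda_0(G)=\re\sum_{1\leq j<r}c_jG^{(j-1)}(\omega)/j!$ and $v''=v-(r,r)$. Then $\Lambda-\Lambda_0$ kills $G_w'$ for $w\in\nabla(v',s')$, and so does $\Res$. By \eqref{eq derivative}, the two functionals are proportional on the lowest level of $\nabla(v'',s'+1)$. So there is $\lambda\in\R$ with
\[
\Lambda=\Lambda_0+\lambda\Res\qquad\text{on }G_{v''}\R[a]_{\leq s'+1}.
\]
Evaluate this at $G_{v''}\Phi^r$. The two expressions for $\Phi$ give $|\lambda|h(v''-(r,r))\leq2^r\eta$. Since $h(w-(1,1))\leq h(w)/2$, we get $|\lambda|h(w_0)\leq\eta$ for $w_0=v''-(2r,2r)$. Thus $|\Lambda_0(G_w)|\leq2\eta$ for all $w\leq w_0$ in $\nabla(v'',s'+1)$.

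Suppose that $J\neq0$, and let $d\geq1$ be maximal with $c_d\neq0$. The numbers $J(a^\iota Q^d)=\re(\omega^\iota c_dQ'(\omega)^d)$, $\iota\in\{0,1\}$, are integers and are not both zero. So $|c_dQ'(\omega)^d|\geq1$. Next,
\[
\Lambda_0(a^\iota G_{w_0}Q^{d-1})=\tfrac1d\re\big(\omega^\iota G_{w_0}(\omega)\,c_dQ'(\omega)^{d-1}\big).
\]
As $|G_{w_0}(\omega)|=1$ and $|Q'(\omega)|=\sqrt3$, this has modulus at least $1/(2\sqrt3\,d)$ for one value of $\iota$. By \eqref{eq cauchy}, its modulus is at most $2\eta(3/5)^{d-1}$. These bounds are incompatible, because $d(3/5)^{d-1}\leq6/5$ and $\eta\leq1/10$.

Hence $\Lambda_0=0$, and $\rho=\alpha-\lambda$ has the required properties.
\end{proof}

\section{Resonant frequencies}\label{sec resonant}

In this section $\theta\in(0,1/20]$ is fixed. Given a path $(u_l)$ indexed by levels, an interval $I$ is \emph{exact} for $\alpha\in\R$ if there is $\rho\in\R$ with
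\[
\rho h(u_l)\in\Z\quad\text{and}\quad|\alpha-\rho|h(u_l)\leq1/10\qquad\text{for all }l\in I.
\]
Two exact intervals that share a level have the same $\rho$.

\begin{lemma}\label{lem barrier}
There are $\eta,c>0$ with the following property. Let $u$ have large level $n$ and slope within $2n^{-1/3}$ of $p$, and let $n^{\theta/2}\leq L\leq n^{4/5}$ be an integer. Let $(u_l)$ be a path that stays within $L^{9/10}$ of $u+(l-n)\bp$ on $I=[n+L,n+2L]$. If $I$ is not exact for $\alpha$, then with probability at least $c$ the walk started at $u$ visits, within $6L-2$ steps, a vertex where $\|\alpha h\|>\eta$.
\end{lemma}

\begin{proof}
Put $j=\lceil17/\theta\rceil$, $\eta=2^{-j-4}C_0^{-j-1}$ and $s=\lfloor L^{1/4}\rfloor$. Call a vertex an \emph{obstacle} if $\|\alpha h\|>\eta$ there. Call $w$ a \emph{seed} if some $\rho$ satisfies $|\alpha-\rho|h(w)\leq\eta$ and $\rho h(w+\gamma_i)\in\Z$ for $0\leq i\leq s/2$.

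Suppose that the walk is at $w_0$. By Theorem \ref{thm rigid}, the triangle $\nabla(w_0+\gamma_{s^2},s)$ contains an obstacle or a seed. By the de Moivre--Laplace theorem, the walk visits that vertex in the next $s^2$ steps with probability $\gg1/s$. The first $L$ steps allow $s^2$ such attempts, so the walk meets an obstacle or a seed with probability $1-o(1)$. We may therefore restart the walk at a seed $w\geq u$ with $|w|\leq n+L$.

Let $i$ be the least integer with $\rho h(w+\gamma_i)\notin\Z$, so that $s/2<i\leq\infty$. By Lemma \ref{lem edge}, $\rho h\in\Z$ on $\nabla(w+\gamma_{i'},i')$ for all $i'<i$. We use the following observation.

\smallskip
$(*)$ If the walk reaches a vertex of such a triangle where $|\alpha-\rho|h>\eta$, then it has met an obstacle.
\smallskip

\noindent Indeed, at the first such vertex we have $\eta<|\alpha-\rho|h\leq C_0\eta<1/2$.

\underline{Case $i>4L$:} The vertices $u_l$ with $l\in I$ satisfy $u_l\leq w+\frac52L\bp$ and lie in $\nabla(w+\gamma_{4L},4L)$. As $I$ is not exact, $|\alpha-\rho|h>1/10$ at one of them. After $3L$ steps the walk lies between $w+\frac52L\bp$ and $w+\gamma_{4L}$ with probability $1-o(1)$. Then $(*)$ applies.

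\underline{Case $i\leq4L$:} Write $w+\gamma_{i-1}=(k_0,m_0)$. By symmetry assume that $w+\gamma_i=(k_0+1,m_0)$. By Lemma \ref{lem edge}, $\rho h(k_0+1,m)\equiv\vartheta$ for $m_0-i\leq m\leq m_0$, where $\|\vartheta\|\geq1/(2n)$. Some power of two $d\leq2n$ satisfies $\|d\vartheta\|\geq1/4$. Factor it as $d=d_1\cdots d_j$, with each factor at most $2(2n)^{1/j}=o(\sqrt i)$.

The $j$th backward difference of $m\mapsto\rho h(k_0+1+j,m)$ is $\rho h(k_0+1,m)$. So its iterated difference with steps $d_1,\dots,d_j$ is congruent to $d\vartheta$ for $m_0-\sqrt i\leq m\leq m_0$. One of the $2^j$ terms of this difference is then at distance at least $2^{-j-2}$ from $\Z$. Hence there are $\gg\sqrt i$ values $m\in[m_0-\sqrt i,m_0]$ with
\[
\|\rho h(k_0+1+j,m)\|\geq2^{-j-2}.
\]
For each such $m$, with probability $\gg1/\sqrt i$ the walk enters the line $k=k_0$ at $(k_0,m)$ and then reads $j+1$ ones. These events are disjoint. On each of them, either $(*)$ applies at $(k_0,m)$, or $|\alpha-\rho|h(k_0+1+j,m)\leq2^{-j-4}$. In the second case $(k_0+1+j,m)$ is an obstacle.
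\end{proof}

\begin{lemma}\label{lem weak}
The system $(X,\mu,T)$ is weakly mixing, and $\sup_\alpha|\hat f_v(\alpha)|\to0$ as $|v|\to\infty$ with $v$ balanced.
\end{lemma}

\begin{proof}
Let $e(\alpha)$ be an eigenvalue. By Proposition \ref{prop eigen}, the probability of meeting an obstacle after level $n$ tends to $0$. Apply Lemma \ref{lem barrier} with $u=v_n$, $u_l=\gamma_l$ and $L=\lfloor n^{4/5}\rfloor$. It shows that $[n+L,n+2L]$ is exact for all large $n$. These intervals overlap, so they share one $\rho$, and $\rho=\alpha$ because $h(\gamma_l)\to\infty$. By Lemma \ref{lem edge}, $\alpha h\in\Z$ on an entire level. Every level has a vertex of height $1$, so $\alpha\in\Z$. Since $\mu$ is ergodic, it is weakly mixing.

The measures $\PP_v$ converge weakly to $\mu$, and each $f\circ T^i$ is continuous $\mu$-almost everywhere. So van der Corput's inequality gives, for every $N$,
\[
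\limsup_v\ \sup_\alpha|\hat f_v(\alpha)|^2\leq\frac1N\sum_{|i|<N}\Big|\int f\circ T^i\,\bar f\,d\mu\Big|.
\]
The right side tends to $0$ by weak mixing.
\end{proof}

For a vertex $v$ of level $n$, put
\[
W=\lfloor n^\theta\rfloor,\qquad L=\lfloor W^{4/5}\rfloor,\qquad D(v)=e^{H(W+L)}/h(v).
\]
When $v$ is balanced, consider the path $u_l=v-\gamma_{n-l}$ and the intervals $[n-(j+1)L,n-jL]$ contained in $[n-W,n]$. Let $Z_v\subset\T$ be the set of $\alpha$ for which at most $(\log n)^{3/2}$ of these intervals are not exact.

\begin{lemma}\label{lem Z}
Let $v$ be balanced, of large level $n$.
\begin{enumerate}
\item If $E\subset\T\setminus Z_v$ has at most $M$ points in each arc of length $D(v)$, then $\sum_E|\hat f_v|^2\ll Mn^{-10}$.
\item No two points of $Z_v$ are at distance $e^{Hb}/h(v)$ with $W^{0.9}\leq b\leq W+W^{0.95}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\alpha\notin Z_v$. Choose $\gg(\log n)^{3/2}$ inexact intervals $[l+L,l+2L]$ whose enlargements $[l,l+6L]$ are disjoint and contained in $[n-W,n]$. By Jensen's inequality,
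\[
\E_v|\varphi_{v_{n-W},v}(\alpha)|^2\leq\E_v\prod_l|\varphi_{v_l,v_{l+6L}}(\alpha)|^2 .
\]
By \eqref{eq compare} and Hoeffding's inequality, the paths that move farther than $W^{2/3}$ from $(u_l)$ contribute $O(\exp(-W^{1/4}))$. For the other paths, use \eqref{eq compare} to replace $\PP_v$ by the unconditioned walk, summed over the $W+1$ possible starting vertices. By Lemmas \ref{lem barrier} and \ref{lem visit}, each enlarged interval in turn contributes a factor at most $1-c'$, with $c'>0$ fixed. The total is $O(n^{-10})$.

If $v_{n-W}$ is within $W^{2/3}$ of $u_{n-W}$, then $1/h(v_{n-W})\leq D(v)$ by \eqref{eq compare}. Apply Lemma \ref{lem sieve} with this event as $\cG$.

(2) Suppose that $\alpha,\alpha'\in Z_v$ and $|\alpha-\alpha'|=e^{Hb}/h(v)$. By \eqref{eq compare}, $|\alpha-\alpha'|h(u_l)\asymp e^{H(l-n+b)}$. Let $d$ run over the powers of two in $[W^{0.85},W^{0.9}/2]$ if $b\leq W$, and in $[W^{0.95},W/2]$ if $b>W$. This gives $\gg\log n$ ranges $[n-b+d,n-b+2d]$ inside $[n-W,n]$, with disjoint interiors.

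In one such range, take a run of consecutive intervals that are exact for both $\alpha$ and $\alpha'$. Let $\rho,\rho'$ be the associated numbers. Along the run, $(\rho-\rho')h(u_l)$ is a nonzero integer of size $O(e^{2Hd})$. By Lemmas \ref{lem edge} and \ref{lem gcd}, the run has length $O(d/\log n)$.

Since $L=o(d/\log n)$, each range contains $\gg\log n$ intervals that are inexact for $\alpha$ or for $\alpha'$. This gives $\gg(\log n)^2$ such intervals in all, contradicting the definition of $Z_v$.
\end{proof}

\begin{proposition}\label{prop Z}
We have $\max_{v\in\cC_n}\sigma_v(Z_v)\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Call a set \emph{$v$-sparse} if it is $D(v)$-separated. We first show that
\begin{equation}\label{eq sparse}
\sum_E|\hat f_v|^2=o(1)\quad\text{uniformly over $v\in\cC_n$ and $v$-sparse $E$.}
\end{equation}
For $\eps>0$, let $\Theta(v)$ be the supremum of $\sum_Ec(\alpha)|\hat f_v(\alpha)|$ over $v$-sparse $E$ and functions $c\colon E\to[0,\eps]$ with $\sum c^2\leq1$. Then $\Theta(v)\leq\eps h(v)$, and $\Theta(v)\ll1$ by \eqref{eq sieve}.

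Let $v$ be balanced of large level $l$, and let $E$ be $v$-sparse. By Lemma \ref{lem Z}(2), $E\cap Z_v$ is $u$-sparse for both predecessors $u$ of $v$. Lemma \ref{lem Z}(1) and \eqref{eq product} therefore give
\[
\Theta(v)\leq\E_v\Theta(v_{l-1})+O(l^{-5}).
\]
Starting from $v\in\cC_n$, iterate this down to a fixed large level $l_0$, stopping at any unbalanced vertex. By Hoeffding's inequality for sampling without replacement, $v_l$ is unbalanced with $\PP_v$-probability at most $2\exp(-l^{1/3}/2)$. Hence $\Theta(v)\ll\eps2^{l_0}+l_0^{-4}$.

By \eqref{eq sieve} and Lemma \ref{lem weak}, a fixed small multiple of $|\hat f_v|$ is an admissible $c$ once $n$ is large. Letting $n\to\infty$, then $\eps\to0$, then $l_0\to\infty$ proves \eqref{eq sparse}.

Now let $r=\exp(HW^{0.9})/h(v)$, and let $E$ be a maximal $r$-separated subset of $Z_v$. Then $Z_v\subset E+[-r,r]$. Let $F$ be the sequence of values of $f$ along the tower $v$. It is a concatenation of copies of the corresponding sequences for the towers $u\leq v$ of level $|v|-\lfloor W^{0.92}\rfloor$. For each such $u$ we have $h(u)=o(1/r)$, and $E$ is $u$-sparse by Lemma \ref{lem Z}(2).

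Split a window $(y,y+1/(2r)]$ according to these copies, and apply Cauchy--Schwarz with weights $h(u)$. Use \eqref{eq sparse} for the complete copies and \eqref{eq sieve} for the at most two incomplete ones. This gives
\[
\sum_{\alpha\in E}\Big|\sum_{y<j\leq y+1/(2r)}F(j)e(j\alpha)\Big|^2=o(r^{-2})
\]
uniformly in $y$. The left side vanishes for $y$ outside an interval of length $2h(v)$. So \eqref{eq gallagher} gives $\sigma_v(E+[-r,r])=o(1)$.
\end{proof}

\section{Thin sets of frequencies}\label{sec thin}

The slopes of the vertices of an antichain in $\cC_n$ are separated by $\gg1/n$. In particular, an antichain has $O(\sqrt n)$ elements. A sequence of subsets of $\cC_n$ is \emph{negligible} if its largest intersection with an antichain has size $o(\sqrt n)$.

A word of length $d\asymp\log n$ is \emph{typical} if its number of ones is within $(\log n)^{3/5}$ of $pd$. By \eqref{eq compare}, the last $d$ digits before $v\in\cC_n$ are typical with $\PP_v$-probability $1-o(1)$. In that case
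\begin{equation}\label{eq typical}
h(v_{|v|-d})=h(v)\exp\big(-Hd+O((\log n)^{3/5})\big).
\end{equation}

Given $\lambda,\eps,\delta>0$ and an integer $g\geq3$, put $N=\lfloor\lambda\log n/(gH)\rfloor$. A \emph{window} is a sequence of vertices $u_0\leq\dots\leq u_N$ whose levels increase by $g$. Associate with it
\[
\Pi(\alpha)=\prod_{i<N}|\varphi_{u_i,u_{i+1}}(\alpha)|^2,\qquad
\cE(\alpha)=\sum_{i<N}\big(1-|\varphi_{u_i,u_{i+1}}(\alpha)|^2\big),
\]
\[
\cR=\{\beta\in\R\colon1\leq\beta h(u_0)\leq n^{0.3},\ \cE(\beta)\leq4\delta\log n\}.
\]
The window is \emph{good} if $h(u_N)\leq n^{\lambda+\eps}h(u_0)$ and $\cR$ is covered by at most $n^{1/2-\lambda+\eps}$ intervals of length $1/h(u_N)$. When $\lambda>1/2+\eps$, this forces $\cR$ to be empty.

Each term of $\cE(\alpha)$ equals $2\E\sin^2(\pi\alpha(R-R'))$, where $R,R'$ are independent copies of the rank increment. Hence $\cE(\alpha-\alpha')\leq2\cE(\alpha)+2\cE(\alpha')$. Also $\Pi\leq e^{-\cE}$. Therefore
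\begin{equation}\label{eq difference}
\Pi(\alpha),\Pi(\alpha')\geq n^{-\delta}\ \text{ and }\ 1\leq|\alpha-\alpha'|h(u_0)\leq n^{0.3}\quad\Longrightarrow\quad|\alpha-\alpha'|\in\cR .
\end{equation}

\begin{lemma}\label{lem EK}
For $\lambda\in[0.4,0.6]$ and $\eps\in(0,1/20]$, there are $g$ and $0<\delta\leq\eps$ with the following property. For every antichain $\cV\subset\cC_n$ and every $d\in[Ng,n^{1/50}]$,
\[
\sum_{v\in\cV}\PP_v\big(\text{the window }u_i=v_{|v|-d+ig}\text{ is not good}\big)\ll n^{1/2-\delta}.
\]
\end{lemma}

\begin{proof}
We choose $\eps'>0$ small, then $g$ large, then $\delta$ small. Call a block of $g$ digits \emph{regular} if it contains at least one $1$ and two $0$'s. Take $g$ so large that a block is irregular with $\mu$-probability less than $\eps'/2$.

By \eqref{eq compare}, we may draw the last $d$ digits according to $\mu$. By Chernoff's bound, apart from a set of words of measure $O(n^{-\delta})$, the window has at most $\eps'N$ irregular blocks and
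\[
n^{\lambda-\eps/4}\leq h(u_N)/h(u_0)\leq n^{\lambda+\eps/4}\quad\text{for every }v\in\cV .
\]
Fix such a word and a power of two $B\in[1,n^{0.3}]$. We count the pairs $(v,\beta)$ with $v\in\cV$, $\beta\in\cR$ and $\beta h(u_0)\in[B,2B]$. For such a pair put
\[
z_i=\big(\beta h(u_i),\ \beta h(u_i+(0,1))\big),
\]
and let $[z_i]$ be the nearest point of $\Z^2$. We use the maximum norm.

Reading a $0$ multiplies a vector $(X,Y)$ of this form by $Y/X$, and reading a $1$ multiplies it by $Y/(Y-X)$. The relative error in each coordinate is $O(1/n)$. These two maps are homogeneous of degree one and preserve a narrow cone around $X/Y=1-p$. On that cone they are Lipschitz with a constant $C_1\geq2$ depending only on $p$. As $|z_i|\ll n^{0.92}$, any two pairs satisfy
\begin{equation}\label{eq lipschitz}
|z_{i+1}-z_{i+1}'|\leq C_1^g|z_i-z_i'|+o(1).
\end{equation}

Put $\eta=C_1^{-g}/10$, and call $i$ \emph{bad} if $|z_i-[z_i]|>\eta$. A regular block can be rearranged to begin with $100$, with $010$ or with $001$. The successive differences of the ranks are $h(u_i)$ and $h(u_i+(0,1))$. So a regular block starting at a bad index contributes at least $4^{-g}\eta^2$ to $\cE(\beta)$. For small $\delta$ there are thus at most $2\eps'N+1$ bad indices.

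There are $O(B)$ possibilities for $[z_0]$, because all slopes are $p+O(n^{-1/2})$. There are at most $2^{N+1}$ possible sets of bad indices. Given that set and $[z_i]$, estimate \eqref{eq lipschitz} leaves $C_1^{O(g)}$ choices for $[z_{i+1}]$. It leaves only one if neither $i$ nor $i+1$ is bad. For $\eps'$ small and $g$ large, $[z_N]$ therefore takes $O(Bn^{\eps/4})$ values.

Each value of $[z_N]$ determines the slope of $v$ up to $O(n^{-\lambda+\eps/4}/B)$. So it is compatible with $O(n^{1-\lambda+\eps/4}/B)$ vertices of $\cV$. Together with $v$, it confines $\beta$ to an interval of length $1/h(u_N)$. Summing over $B$, the covering numbers of $\cR$ add up over $\cV$ to $O(n^{1-\lambda+\eps/2}\log n)$. By Markov's inequality, only $O(n^{1/2-\eps/3})$ vertices give a window that is not good.
\end{proof}

\begin{proposition}\label{prop thin}
There are $\eps_0,\kappa_0\in(0,1/20)$, depending only on $p$, with the following property. Call a Borel set $Y\subset\T$ \emph{$v$-thin} if its intersection with each arc of length $n^{1/2-\eps_0}/h(v)$ is covered by $n^{\kappa_0}$ arcs of length $1/h(v)$. Then $\sigma_v(Y)=o(1)$, uniformly over $v\in\cC_n$ outside a negligible set and over $v$-thin $Y$.
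\end{proposition}

\begin{proof}
Let $g_1,\delta_1$ be given by Lemma \ref{lem EK} for $(\lambda,\eps)=(0.6,1/20)$. Put $\eps_0=\delta_1/40$ and $\theta=\delta_1/100$. Let $g_2,\delta_2$ be given by the same lemma for $(1/2-\eps_0,\eps_0)$, and put $\kappa_0=\delta_2/2$.

By Proposition \ref{prop Z} we may assume that $Y\cap Z_v=\emptyset$. Divide $\T$ into $h(v)$ equal arcs. In each arc that meets $Y$, choose a point of $Y$ where $|\hat f_v|^2$ is at least half its supremum on that part of $Y$. These points form a set $E$ with $\sigma_v(Y)\leq2\sum_E|\hat f_v|^2\ll1$.

\underline{Step 1: extending the range of scales.} Consider the window with the second set of parameters that ends at $u_N=v$. Let $\cG$ be the event that it is good and its word is typical. Outside a negligible set, $\PP_v(\cG)\to1$. On $\cG$, by \eqref{eq typical}, $E$ has at most $n^{\kappa_0+o(1)}$ points in each arc of length $1/h(u_0)$. Put
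\[
E'=\{\alpha\in E\colon\PP_v(\cG\text{ and }\Pi(\alpha)\geq n^{-\delta_2})\geq n^{-\delta_2}\}.
\]
Lemma \ref{lem sieve} gives $\sum_{E\setminus E'}|\hat f_v|^2=o(1)$.

Fix an arc of length $n^{0.7}/h(v)$. On $\cG$, by \eqref{eq difference}, only $O(n^{2\eps_0})$ points of $E$ in this arc satisfy $\Pi\geq n^{-\delta_2}$. Taking expectations, the arc contains $O(n^{2\eps_0+\delta_2})$ points of $E'$, hence at most $n^{4\eps_0}$.

\underline{Step 2: descending through $n^{2\theta}$ blocks.} Now use the first set of parameters and the corresponding $N$. Let $I=\lfloor n^{2\theta}\rfloor$. For $0\leq i\leq I$ put $w_i=v_{|v|-ig_1}$ and
\[
\Pi_i=\prod_{j=1}^i|\varphi_{w_j,w_{j-1}}|^2,\qquad S_i=\{\alpha\in E'\colon\Pi_i(\alpha)\geq n^{-\delta_1}\}.
\]
Let $\cG_i$ be the event that $h(w_{\min(i,N)})\geq n^{-0.7}h(v)$ and that the windows $(w_j,\dots,w_{j-N})$ are good for $N\leq j\leq i$. By Lemma \ref{lem EK} and Markov's inequality, $\PP_v(\cG_I^c)\leq n^{-\delta_1/3}$ outside a negligible set.

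On $\cG_i$, the set $S_i$ has at most $n^{4\eps_0}$ points in each arc of length $1/h(w_i)$. For $i\leq N$ this is Step 1. For $i>N$ it follows from the case $i=N$, because \eqref{eq difference} forbids all distances in $[1/h(w_N),1/h(w_i)]$.

Let $\tau(\alpha)$ be the first $i$ such that $\cG_i$ fails, or $\alpha\notin S_i$, or $i=I$. By \eqref{eq product} and optional stopping,
\[
\sum_{E'}|\hat f_v|^2\leq\E_v\sum_{i=1}^I\ \sum_{\tau(\alpha)=i}|\hat f_v(\alpha)|\,|\hat f_{w_i}(\alpha)|\,\Pi_i(\alpha)^{1/2}.
\]
If $\tau(\alpha)=i$, then $\cG_{i-1}$ holds and $\alpha\in S_{i-1}$. So $\sum_{\tau(\alpha)=i}|\hat f_{w_i}(\alpha)|^2\ll n^{4\eps_0}$ by \eqref{eq sieve}.

Apply Cauchy--Schwarz separately for the three reasons for stopping. The first occurs for at most one $i$, and only on $\cG_I^c$. The second gives $\Pi_i<n^{-\delta_1}$. For the third, $1/h(w_I)\geq D(v)$, so Lemma \ref{lem Z}(1) gives $\sum_{S_I}|\hat f_v|^2\ll n^{-9}$ on $\cG_I$. Altogether
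\[
\sum_{E'}|\hat f_v|^2\ll n^{2\eps_0}\big(n^{-\delta_1/3}+In^{-\delta_1/2}+n^{-4}\big)=o(1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec proof}

Let $t\to\infty$, and put $n=\lfloor(\log t)/H\rfloor$ and
\[
\cV_t=\{v\in\cC_n\colon t/K\leq h(v)\leq Kt\}.
\]
Chains in $\cV_t$ have bounded length, so $\cV_t$ is a union of $O(1)$ antichains. \emph{Almost every} $v\in\cV_t$ means all but $o(\sqrt n)$. Fix $\eps=\eps_0/4$.

We first choose a direction in which $h$ varies slowly. By Dirichlet's theorem, there is $\bq=(q_1,-q_2)$, with positive integers $q_2\asymp q_1\leq n^{\eps/4}$, such that $\Delta_0=|q_1\log p-q_2\log(1-p)|\ll n^{-\eps/4}$. Write
\[
\Delta=\max(\Delta_0,q_1/\sqrt n)=n^{-\chi},\qquad\text{so that }\eps/5\leq\chi\leq1/2 .
\]
For $\lambda\in[1/2+\eps,1-\eps]$, put $\lambda_0=\chi(\lambda-1/2+\eps/2)$ and $J=\lceil n^{\chi-\lambda_0}\rceil$. Then
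\begin{equation}\label{eq parameters}
\lambda_0\geq\frac{\eps^2}5,\qquad\lambda-\lambda_0\geq\frac12+\frac\eps4,\qquad J^2\Delta\geq n^{\eps^2/5},\qquad\lambda+\chi-2\lambda_0\leq1-\frac\eps2 .
\end{equation}

Let $d=\lfloor\lambda\log n/H\rfloor$ and $d_0=\lfloor\lambda_0\log n/H\rfloor$. Write the last $d$ digits before $v$ as $zy$, where $y$ has length $d_0$. A \emph{class} $\cA$ is the set of such words with prescribed typical numbers of ones in $z$ and in $y$. There are $O((\log n)^{6/5})$ classes. A class determines the vertices $u=v_{|v|-d}$ and $w=v_{|v|-d_0}$, whose heights are $h(v)n^{-\lambda+o(1)}$ and $h(v)n^{-\lambda_0+o(1)}$.

Each word of $\cA$ gives a copy of the tower $u$ inside the tower $v$. Its relative position is
\[
\pi_v(zy)=\frac{\rk_{|v|}-\rk_{|v|-d}}{h(v)}=\pi_v(y)+\pi_v^\cA(z),
\]
where the two terms are the contributions of the digits of $y$ and of $z$. Each is a sum of ratios $h(v-w')/h(v)$, where $|w'|\leq d$ and $w'$ does not depend on $v$.

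Fix a smooth $\psi\colon\R\to[0,1]$ that equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. Put $\ell=n^{-\lambda}\exp((\log n)^{2/3})$. For two classes $\cA,\cA'$ define
\[
\nu_v(\xi)=\ell\sum_{zy\in\cA}\ \sum_{z'y'\in\cA'}\psi(\tau/\ell)\,e(\xi\tau),\qquad\tau=\pi_v(zy)-\pi_v(z'y')-\frac t{h(v)} .
\]
This is the Fourier transform of the offsets between the copies that a shift by $t$ brings close together. Distinct copies are disjoint, so $\nu_v(0)\leq n^{o(1)}$.

\begin{proposition}\label{prop offsets}
There is $\zeta>0$, depending only on $p$, such that the following holds for all fixed $\lambda\in[1/2+\eps,1-\eps]$ and $\kappa>0$. For almost every $v\in\cV_t$ and all pairs of classes,
\[
|\nu_v(\xi)|\leq2n^{-\zeta}\qquad\text{whenever }n^{\lambda+\kappa}\leq|\xi|\leq n^{\lambda+\zeta}.
\]
\end{proposition}

\begin{proof}
We average over progressions $v+j\bq$ with $0\leq j<J$. Their diameter is $o(\sqrt n)$, and Step 1 shows that $\log h$ changes by $o(1)$ along them. So, after doubling $K$, it is enough to prove the following. For almost every $v$, the estimate holds at $v+j\bq$ for all but $o(J)$ values of $j$.

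Let $\delta$ be given by Lemma \ref{lem EK} for the parameters $(1/2+\eps/5,\eps/10)$. Put $c_1=\min(\delta/4,\eps^2/20)$.

\underline{Step 1: an exponential sum.} For words $y,y'$ of length $d_0$, put
\[
\tau(j)=\pi_{v+j\bq}(y)-\pi_{v+j\bq}(y')-t/h(v+j\bq).
\]
We claim that there is $c_2\in(0,c_1]$, depending only on $p$, such that for almost every $v$ and all $y,y'$,
\begin{equation}\label{eq weyl}
\Big|\frac1J\sum_{j<J}e(\xi\tau(j))\Big|\ll n^{-c_2}\qquad\text{for }n^{\lambda_0+c_1}\leq|\xi|\leq n .
\end{equation}

Extend $h$ to real arguments by the Gamma function, and put $\phi(j)=\log(t/h(v+j\bq))$. If $x$ is the slope of $v$, then
\[
\phi'(0)=q_1\log x-q_2\log(1-x)+O(q_1/n).
\]
The main term has modulus $\Delta_0$ at $x=p$, and its derivative in $x$ is $\asymp q_1$. Hence $\phi'(0)=O(\Delta)$, and $|\phi'(0)|\geq\Delta/\log n$ outside a negligible set. On $[0,J]$ we have $0\leq\phi''\ll q_1^2/n\leq\Delta^2$. The sign holds because $(\log\Gamma)''$ is positive and decreasing. For $r\geq3$ we have $|\phi^{(r)}|\ll q_1^r/n^{r-1}\leq\Delta^rn^{-1/2}$.

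By Fa\`a di Bruno's formula, $e^{-\phi}(e^\phi)^{(r)}$ is a positive combination of the terms $(\phi')^{r-2i}(\phi'')^i$, up to $O(\Delta^rn^{-1/2})$. These terms all have the same sign, and $e^\phi\asymp1$. The $r$th derivative of $\pi_{v+j\bq}(y)$ is $O((dq_1/n)^r)$, which is much smaller. So for each fixed $r\geq1$,
\[
|\tau^{(r)}|\ll\Delta^r\ \text{ on }[0,J],\qquad|\tau^{(r)}(0)|\gg(\Delta/\log n)^r .
\]

By \eqref{eq parameters}, we may replace $\xi\tau$ by its Taylor polynomial $\sum a_rj^r$ of degree $D=\lceil10/\eps^2\rceil$, with error $O(1/n)$. Let $r\geq1$ be minimal with $|\xi|\Delta^r\leq n^{-c_1}$. Then $r\leq D$ and $|\xi|(J\Delta)^r\geq n^{c_1}$. For $r=1$ this is the lower bound on $|\xi|$. For $r\geq2$ it follows from minimality and $J^2\Delta\geq n^{2c_1}$. Thus
\[
n^{c_1-o(1)}J^{-r}\leq|a_r|\ll n^{-c_1},
\]
and Weyl's estimate gives \eqref{eq weyl} with $c_2=c_1/(2C_D)$, where we take $C_D\geq1$.

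\underline{Step 2: the lower digits.} For a class $\cA$ put $S(\xi)=\sum_ze(\xi\pi_v^\cA(z))$. It has $n^{\lambda-\lambda_0+o(1)}$ terms, and their mean is $\varphi_{u,w}(\xi/h(v))$.

By \eqref{eq parameters}, the window that starts at $u$ ends below the level of $w$. For almost every $v$, it is good with $\PP_v$-probability at least $1-n^{-\delta/2}$. In that case $\cR$ is empty, so $\Pi(\beta)\leq n^{-4\delta}$ whenever $1\leq\beta h(u)\leq n^{0.3}$. Each class has probability $n^{-o(1)}$. Conditioning on the class and then on the window, we get
\begin{equation}\label{eq S}
|S(\xi)|\leq n^{\lambda-\lambda_0-\delta/3}\qquad\text{for }\tfrac12n^{\lambda+\kappa}\leq\xi\leq n^{\lambda+1/4}.
\end{equation}

\underline{Step 3: a second moment.} Put $\zeta=c_2/10$ and fix $\xi_0\in[n^{\lambda+\kappa},n^{\lambda+\zeta}]$. Along the progression, $\pi^\cA(z)$ changes by at most $n^{-\lambda_0+o(1)}Jq_1/n$. In the definition of $\nu_{v+j\bq}(\xi_0)$, replace $\pi^\cA_{v+j\bq}$ and $\pi^{\cA'}_{v+j\bq}$ by $\pi^\cA_v$ and $\pi^{\cA'}_v$. By the last inequality in \eqref{eq parameters}, this changes its value by at most $n^{\zeta-\eps/4+o(1)}$.

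After this replacement, Fourier inversion shows that the pair $(y,y')$ contributes
\[
\int_\R G(\xi)\,e(\xi\tau(j))\,d\xi,\qquad G(\xi)=\ell^2\,\hat\psi(\ell(\xi-\xi_0))\,S(\xi)\overline{S'(\xi)},
\]
where $S'$ is the sum attached to $\cA'$. By \eqref{eq mean}, $\|G\|_1\leq n^{-\lambda_0+o(1)}$. The part $|\xi-\xi_0|>\xi_0/2$ contributes $O(n^{-10})$. On the rest, $|G|\leq n^{-2\lambda_0-\delta/2}$ by \eqref{eq S}.

Square the integral over the rest and average over $j$. Use the bound on $|G|$ for pairs of frequencies at distance at most $n^{\lambda_0+c_1}$, and \eqref{eq weyl} for the other pairs. The average is at most $n^{-2\lambda_0-c_2+o(1)}$.

A pair $(y,y')$ contributes for some $j$ only if $|\tau(0)|\leq n^{-\lambda_0+o(1)}$. There are at most $n^{\lambda_0+o(1)}$ such pairs. By Minkowski's inequality,
\[
\frac1J\sum_{j<J}|\nu_{v+j\bq}(\xi_0)|^2\leq n^{-10\zeta+o(1)} .
\]
The derivative of $\nu$ is at most $n^{-\lambda+o(1)}$ in modulus, and $|\nu|$ is even. So it suffices to have $|\nu|\leq n^{-\zeta}$ on a grid of spacing $n^{\lambda-2\zeta}$, which has $O(n^{3\zeta})$ points. By Chebyshev's inequality, this holds for all pairs of classes and all but $o(J)$ values of $j$.
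\end{proof}

\begin{proposition}\label{prop local}
For almost every $v\in\cV_t$ we have $\int e(-t\alpha)\,d\sigma_v(\alpha)=o(1)$.
\end{proposition}

\begin{proof}
Decrease $\zeta$ so that $R=(1/2-2\eps)/\zeta$ is an integer, and fix $0<\kappa<\min(\zeta,\kappa_0/(R+1))$. For $1\leq i\leq R+1$ put $\lambda_i=1/2+\eps+(i-1)\zeta$ and $L_i=h(v)n^{-\lambda_i}$. Assume that $v$ satisfies Proposition \ref{prop offsets} for $\lambda_1,\dots,\lambda_R$.

Let $Y_i$ be the set of $\alpha\in\T$ such that $|\nu_v(\alpha h(v))|\geq(\log n)^{-3}$ for some pair of classes at $\lambda=\lambda_i$. Suppose that $\alpha_1,\dots,\alpha_M$ satisfy this for the same pair, and that their mutual distances lie in $[n^\kappa/L_i,n^\zeta/L_i]$. Since $\nu_v$ is the transform of a positive measure, Cauchy--Schwarz gives
\[
M^2(\log n)^{-6}\leq\nu_v(0)\sum_{j,j'}|\nu_v((\alpha_j-\alpha_{j'})h(v))|\leq n^{o(1)}(M+M^2n^{-\zeta}).
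\]
Thus $M\leq n^{o(1)}$.

Let $Y_i^+$ be the $2n^\kappa/L_i$-neighbourhood of $Y_i$. In each arc of length $1/L_{i+1}$, it is covered by $n^{\kappa+o(1)}$ arcs of length $1/L_i$. Hence, in each arc of length $1/L_{R+1}$, the set $Y=\bigcap_{i\leq R}Y_i^+$ is covered by $n^{R\kappa+o(1)}$ arcs of length $1/L_1$.

Convolve the indicator of the $n^\kappa/L_i$-neighbourhood of $Y_i$ with the Fej\'er kernel of degree $\lfloor L_i\rfloor$. This gives a trigonometric polynomial $0\leq P_i\leq1$ with $1-P_i\ll n^{-\kappa}$ on $Y_i$ and $P_i\ll n^{-\kappa}$ outside $Y_i^+$. Put $P=\prod_iP_i$, so that
\[
1=P+\sum_{i=1}^RQ_i,\qquad Q_i=(1-P_i)\prod_{i'>i}P_{i'} .
\]

We claim that $\int e(-t\alpha)Q_i\,d\sigma_v=o(1)$. Use the classes at $\lambda=\lambda_i$. By Parseval's identity, discarding the words that belong to no class changes the integral by $o(1)$. A pair of classes, with lower vertices $u,u'$, contributes
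\[
\frac{h(u)h(u')}{\ell\,h(v)}\int Q_i(\alpha)\,\hat f_u(\alpha)\overline{\hat f_{u'}(\alpha)}\,\nu_v(\alpha h(v))\,d\alpha .
\]
Indeed, $Q_i\hat f_u\overline{\hat f_{u'}}$ has degree at most $2\ell h(v)$, so the cutoff $\psi$ affects only terms whose integral is zero. This contribution is at most $\sup_\alpha|Q_i(\alpha)\nu_v(\alpha h(v))|\leq(\log n)^{-3}$ in modulus. There are $O((\log n)^{12/5})$ pairs of classes, so the claim follows.

It remains to show that $\int P^2\,d\sigma_v=o(1)$. Cut the tower $v$ into copies of the towers $u$ of level $|v|-\lfloor(\lambda_1-\kappa)\log n/H\rfloor$, and discard the copies given by atypical words. The others have height $L_1n^{\kappa+o(1)}$, which is much larger than the degree of $P$. After convolution with the coefficients of $P$, the supports of these copies overlap at most twice. By Parseval's identity,
\[
\int P^2\,d\sigma_v\ll\E_v\big[1_{\rm typical}\,\sigma_u(Y)\big]+o(1).
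\]
The set $Y$ is $u$-thin for each such $u$, by the choice of $\eps$ and $\kappa$. Translates of antichains are antichains. So \eqref{eq compare} shows that, for almost every $v$, the vertex $u$ avoids the negligible set of Proposition \ref{prop thin} with $\PP_v$-probability $1-o(1)$. That proposition completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix a large $K$, and let $v^*(x)$ be the last vertex on the path of $x$ whose height is at most $Kt$. By Kolmogorov's inequality, with probability $1-O(1/K)$ the vertex $v_l$ is within $\sqrt{Kn}$ of $l\bp$ for all $l\leq2n$. In this proof the constants in $O(\cdot)$ do not depend on $K$. On that event, Stirling's formula gives $\log h(v_l)=Hl+O(\sqrt{Kn})$ for $n/2\leq l\leq2n$. So $v^*\in\cV_t$ and $h(v^*)\geq Kt/C_0$.

The event $\{v^*=v\}$ says that the path visits $v$ and that its next digit lies in a given set. Conditionally on it, the rank in the tower $v$ is uniform. Unless this rank is one of the last $t$, the map $T^t$ adds $t$ to it. So the conditional mean of $f\circ T^t\,\bar f$ is within $t/h(v)$ of $\int e(-t\alpha)\,d\sigma_v$.

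Each vertex of $\cC_n$ is visited with probability $O(n^{-1/2})$. Proposition \ref{prop local} therefore gives
\[
\limsup_{t\to\infty}\Big|\int f\circ T^t\,\bar f\,d\mu\Big|=O(1/K).
\]
Since $K$ is arbitrary, these correlations tend to $0$. Mean-zero functions of finitely many digits are dense among the mean-zero functions of $L^2(\mu)$, so polarization shows that $T$ is mixing.
\end{proof}

\appendix

\section{A criterion for eigenvalues}

The following necessary condition is of a standard kind. See \cite{Hos} for substitutions and \cite{AP,PS} for the Pascal adic transformation.

\begin{proposition}\label{prop eigen}
If $e(\alpha)$ is an eigenvalue of $(X,\mu_p,T)$, then $\|\alpha h(v_l)\|\to0$ almost surely.
\end{proposition}

\begin{proof}
Let $g$ be an eigenfunction with $|g|=1$, and put $g_l=\E[g\mid x_0,\dots,x_{l-1}]$. Let $y$ be a word of length $l$ that leads to $v$. The map $T^{h(v)}$ sends the cylinder $[y10]$ onto $[y01]$, so $g_{l+2}(y01)=e(\alpha h(v))g_{l+2}(y10)$. Hence
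\[
|1-e(\alpha h(v))|\,|g_l(y)|\leq|g_l(y)-g_{l+2}(y01)|+|g_l(y)-g_{l+2}(y10)| .
\]
Martingale increments are orthogonal, so
\[
\sum_l\E\big[|g_l|^2\|\alpha h(v_l)\|^2\big]\ll\sum_l\E|g_{l+2}-g_l|^2<\infty .
\]
Since $|g_l|\to1$ almost surely, the result follows.
\end{proof}

\end{document}
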